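\documentclass[12pt,oneside,openany,leqno]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[chapter]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{chapter}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Sk}{\mathrm{Sk}}
\DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\orc}{orc}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\wid}{wid}
\DeclareMathOperator{\rank}{rank}
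\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Mean dimension and comparison without Rokhlin towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the lower bound in the Phillips--Toms conjecture for all
countably infinite amenable groups. If such a group acts on an infinite
compact metrizable space, and the action is minimal or free, then the
radius of comparison of the crossed product is at least half the mean
dimension. No Rokhlin property is assumed. In particular, a simple
crossed product can be $\mathcal Z$-stable only if the mean dimension is
zero. We also show that the orbit radius of comparison of every action
of such a group on a compact metrizable space is exactly half its mean
dimension.

\medskip
\noindent\textbf{Keywords:} mean dimension, radius of comparison,
amenable group, crossed product, complex cobordism.
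\end{abstract}

\tableofcontents

\chapter{Introduction and preliminaries}

\section{Introduction}

The purpose of this paper is to show that mean dimension always
obstructs comparison in a crossed product, whether or not the action has
Rokhlin towers. Let a countably infinite discrete amenable group $\Gamma$
act freely and minimally on a compact metrizable space $X$. The
Phillips--Toms conjecture predicts that the radius of comparison of
\cite{Toms} and the mean dimension of \cite{LW} are related by
\[
 \rc(\mathrm C(X)\rtimes\Gamma)=\tfrac12\mdim(X,\Gamma).
\]
The inequality $\leq$ holds when the action has the uniform Rokhlin
property (URP) and Cuntz comparison of open sets (COS)
\cite[Theorem~4.8]{Niu}. In the other direction, Giol and Kerr
constructed minimal homeomorphisms whose crossed products have positive
radius of comparison \cite{GK}, and Hirshberg and Phillips obtained lower
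bounds in terms of cohomological substitutes for mean dimension
\cite{HP}. The inequality $\geq$ itself was recently proved for
$\Gamma=\mathbb Z$ by OpenAI \cite{OAI}, and then for free minimal
actions with URP by Elliott and Niu \cite[Theorem~1.2]{EN}.

Towers are used in both of these proofs, and it is not known whether
every free minimal action has URP. Without that hypothesis it was not
known that positive mean dimension rules out $\mathcal Z$-stability. We
remove the hypothesis and keep the sharp constant.

\subsection{The lower bound}

Our main result needs only one of the two standing assumptions of the
conjecture.

\begin{introthm}[Theorem~\ref{main}]\label{intro-main}
Let a countably infinite discrete amenable group $\Gamma$ act on an
infinite compact metrizable space $X$. If the action is minimal or free,
then
\[
 \rc(\mathrm C(X)\rtimes\Gamma)\geq\tfrac12\mdim(X,\Gamma)
 \qquad\text{in }[0,\infty].
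\]
\end{introthm}

Thus one of the two inequalities in the conjecture holds in full
generality, and the conjectured equality holds whenever the mean
dimension is infinite. At the other extreme, we obtain a necessary
condition for classifiability.

\begin{introcor}[Corollary~\ref{Z-stable}]
Let a countably infinite discrete amenable group $\Gamma$ act on a
compact metrizable space $X$. If $\mathrm C(X)\rtimes\Gamma$ is simple
and $\mathcal Z$-stable, then $\mdim(X,\Gamma)=0$.
\end{introcor}

We do not prove the upper bound beyond the cases already known. Nor do we
prove that $\mathcal Z$-stability implies the small boundary property, as
conjectured in \cite{Gardella}; the corollary gives the weaker conclusion
that the mean dimension vanishes.

\subsection{Orbit radius of comparison}

Elliott, Li, Niu, and Wang introduced the orbit radius of comparison
$\orc(A,\alpha)$ as a substitute for mean dimension when the coefficient
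algebra $A$ is noncommutative \cite[Section~4.3]{ELNW}. They showed that
it bounds the radius of comparison of the crossed product from above
under weak Rokhlin and comparison hypotheses, and that it is at most half
the mean dimension when $A$ is commutative. The last estimate is always
an equality.

\begin{introthm}[Theorem~\ref{orbit}]
For every action $\alpha$ of a countably infinite discrete amenable group
$\Gamma$ on a nonempty compact metrizable space $X$,
\[
 \orc(\mathrm C(X),\alpha)=\tfrac12\mdim(X,\Gamma).
\]
\end{introthm}

\subsection{Positive elements of small rank}

The test elements in \cite{OAI,EN} come from sums of line bundles over
products of tori. Their rank is comparable to the degree of the
characteristic class that they carry. They must therefore be placed
economically along an orbit, and towers determine where to place them.

We use a single line bundle over a large complex projective space. Its
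rank is negligible in comparison with the degree of the class it carries.
We can then afford to place it at every point of an orbit, and to select
the copies we need afterwards. The selection need not be equivariant, so
an ordinary subset of the group can do the work of a tower.

An embedding of $\CP^q$ in a cube would use about twice its dimension and
lose a factor of two. We instead map it into the cube generically, and
allow for all the lines that are compatible with a given point of the
cube. A dimension count shows that there are, up to a small error, few
such lines. They are all detected by one continuous positive matrix of
small rank (Lemma~\ref{code}). The count uses algebraically independent
vertex values, a classical device in dimension theory, and is analogous
to the generalized Singleton bound for list decoding \cite{ST}.

Comparison of this matrix with a trivial element gives linear maps into
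spaces of small dimension. Chapter~\ref{ch-small-rank} bounds the mean
dimension in terms of these maps, and Chapter~\ref{ch-comparison}
constructs them from comparison.

\subsection{Compression of maps into cubes}

To bound mean dimension, one pushes a map into a cube onto a low
skeleton, keeping fixed the coordinates that are already on the boundary.
The linear maps just mentioned show only that an obstruction vanishes in
complex cobordism. Chapter~\ref{ch-compression} shows that this suffices
for large Cartesian powers of the map.

The idea of using complex cobordism to compress Cartesian powers, and of
introducing a parameter with many zero coordinates, comes from \cite{OAI}
and its companion preprint. Their compression theorem, restated in
\cite[Theorem~3.1]{EN}, concerns a particular bundle over a product of
tori and does not apply to our bundle. We prove the statement we need
(Theorem~\ref{compression}) from the Hopkins--Smith form of the
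nilpotence theorem. No result of \cite{OAI,EN} is used in the proofs.

\section{Notation and preliminaries}

Throughout, $\Gamma$ is a countably infinite discrete amenable group
acting on a nonempty compact metrizable space $X$, and
$B=\mathrm C(X)\rtimes\Gamma$. The letter $\mu$ ranges over the invariant
Borel probability measures on $X$.

\subsection{Traces and Cuntz comparison}

Tracial states are extended to matrices without normalization, and
$\mathrm d_\tau(a)=\lim_n\tau(a^{1/n})$. We write $a\precsim b$ if
$v_n^*bv_n\to a$ for some sequence $(v_n)$. A number $r\geq0$ is a
\emph{comparison bound} for $B$ if
\[
 \mathrm d_\tau(a)+r<\mathrm d_\tau(b)\quad(\tau\in\mathrm T(B))
 \quad\Longrightarrow\quad a\precsim b,
 \qquad a,b\in\mathrm M_\infty(B)_+.
\]
The infimum of the comparison bounds is $\rc(B)$. Each
$\tau\in\mathrm T(B)$ restricts to an invariant measure $\mu$, and
$\mathrm d_\tau(a)=\int\rank a\,d\mu$ for
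$a\in\mathrm M_n(\mathrm C(X))_+$.

For $x\in X$, the representation $\pi_x$ of $B$ on $\ell^2(\Gamma)$ is
given by $\pi_x(f)\delta_g=f(gx)\delta_g$ and
$\pi_x(u_h)\delta_g=\delta_{hg}$. We use the same symbol for its matrix
amplifications. For a finite set $W\subseteq\Gamma$, let $\Pi_W(b)(x)$ be
the compression of $\pi_x(b)$ to $\ell^2(W)\otimes\C^n$. If
$b\in\mathrm M_n(\mathrm C^*(\Gamma))$, this matrix does not depend on
$x$. We write $\tau_0$ for the canonical trace on $\mathrm C^*(\Gamma)$.

\subsection{F\o lner sets, tilings, and mean dimension}

A statement holds for all \emph{sufficiently invariant} $W$ if there are
a finite $K\subseteq\Gamma$ and $\delta>0$ such that it holds for every
nonempty finite $W$ with $|KW\setminus W|<\delta|W|$. The notation
$o(|W|)$ refers to the same limit. For a real continuous function $\psi$
on $X$,
\begin{equation}\label{averages}
 \max_{x\in X}\sum_{g\in W}\psi(gx)
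 \leq|W|\max_\mu\int\psi\,d\mu+o(|W|),
\end{equation}
because limits of the orbit averages are invariant measures. For
$b\in\mathrm M_n(\mathrm C^*(\Gamma))_+$ and a continuous function $h$,
the finite-section trace formula \cite[Section~4.3]{ELNW} gives
\begin{equation}\label{szego}
 \Tr h(\Pi_W(b))=|W|\,\tau_0(h(b))+o(|W|).
\end{equation}
In particular, for fixed $\gamma>0$, at most
$\mathrm d_{\tau_0}(b)|W|+o(|W|)$ eigenvalues of $\Pi_W(b)$ exceed
$\gamma$.

By \cite[Theorem~4.3]{DHZ}, $\Gamma$ can be partitioned into right
translates of finitely many finite shapes, and the shapes can be chosen
as invariant as we please.

For a finite open cover $\mathcal U$, let $\mathcal D(\mathcal U)$ be the
least order of a finite open refinement, where the order is the maximal
multiplicity minus one. Put
$\mathcal U^W=\bigvee_{g\in W}g^{-1}\mathcal U$. Then
\[
 \mdim(X,\Gamma)=\sup_{\mathcal U}\lim_W
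 \frac{\mathcal D(\mathcal U^W)}{|W|}.
\]

\subsection{Complex cobordism}

We call a map of spectra \emph{$\MU$-null} if its smash product with
$\MU$ is null as a map of $\MU$-modules. A map from a finite complex $T$
to $S^N$ is $\MU$-null exactly when its class in $\widetilde{\MU}^N(T)$
vanishes. The Spanier--Whitehead dual of an $\MU$-null map of finite
spectra is $\MU$-null.

We need the following form of the nilpotence theorem \cite{DHS}, due to
Hopkins and Smith. See \cite[Section~3]{Mathew} and
\cite[Appendix~B]{BHS}, and also \cite{HPS}.

\begin{thm}[Hopkins--Smith]\label{HS}
For every prime $p$ and $\delta>0$ there is a constant $c$ with the
following property. If $E$ is a connective $p$-local spectrum and
$n\geq0$, then every element of $\pi_nE$ of $\BP$-Adams filtration at
least $\delta n+c$ is zero.
\end{thm}

\begin{cor}\label{ghosts}
For every $\delta>0$ there is a constant $c$ with the following property.
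Let $N,n\geq0$, and let $T$ be a finite complex of dimension at most
$N+n$. If $\theta\colon T\to S^N$ factors stably through a composite of
at least $\delta n+c$ $\MU$-null maps of finite spectra, then $\theta$ is
stably null.
\end{cor}

\begin{proof}
By duality, $\theta$ is an element of $\pi_n$ of the connective spectrum
$\Sigma^{N+n}DT$. It suffices to show that this element vanishes at each
prime $p$. Let $j$ be the number of $\MU$-null maps. Their duals are null
after smashing with $\BP$, so the element has $\BP$-Adams filtration at
least $j$. The fiber of the unit of $\BP$ is $(2p-3)$-connective. The
element therefore vanishes if $j(2p-3)>n$. Taking $c\geq1$, this covers
all primes with $2p-3>1/\delta$. Theorem~\ref{HS} applies to the finitely
many remaining primes.
\end{proof}

\chapter{Compression of maps into cubes}\label{ch-compression}

This chapter is purely topological. We attach an obstruction to the
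problem of pushing a map into a skeleton of a cube. We show that the
obstruction is complete in the stable range, and that for large powers
only its image in complex cobordism matters. The last section gives a
geometric criterion for that image to vanish.

\section{Width and the obstruction map}

Let $\Sk_m\subseteq[-1,1]^N$ be the $m$-skeleton, which consists of the
points with at most $m$ coordinates in $(-1,1)$.

\begin{defn}
Let $Y$ be a compact polyhedron and let $F\colon Y\to[-1,1]^N$ be
piecewise linear. A continuous map $G\colon Y\to[-1,1]^N$ is
\emph{adapted} to $F$ if $G_c(y)=F_c(y)$ whenever $|F_c(y)|=1$. The
\emph{width} $\wid(F)$ is the least $m$ for which some adapted map takes
values in $\Sk_m$.
\end{defn}

Width is subadditive under Cartesian products, so the limit
\[
 \wid_\infty(F)=\lim_{u\to\infty}\frac{\wid(F^{\times u})}u
\]
exists. Let $Z^m$ be the set of $z\in[-2,2]^N$ with at least $m$
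coordinates equal to zero. Let $\partial_F$ be the set of
$(y,z)\in Y\times Z^0$ such that, for some $c$,
\[
 |z_c|=2,\qquad\text{or}\qquad |F_c(y)|=1\text{ and }F_c(y)z_c\leq0.
\]
Put $T^0(F)=(Y\times Z^0)/\partial_F$, and let $T^m(F)$ be the image of
$Y\times Z^m$ in it. This is a decreasing filtration by finite pointed
subcomplexes. We have $\|F(y)-z\|_\infty\geq1$ on $\partial_F$. With
$S^N=\R^N/\{\|w\|_\infty\geq1\}$, we can therefore define
\[
 \Theta_F\colon T^0(F)\longrightarrow S^N,\qquad
 \Theta_F(y,z)=[F(y)-z].
\]
If $F(Y)\subseteq\Sk_m$, then $\Theta_F$ is constant on $T^{m+1}(F)$.
Directly from the definitions,
\begin{equation}\label{products}
 T^m(F\times F')=\bigcup_{i+j=m}T^i(F)\wedge T^j(F'),\qquad
 \Theta_{F\times F'}=\Theta_F\wedge\Theta_{F'}.
\end{equation}

\section{The stable range}

\begin{lem}\label{stable-range}
Suppose that $m\geq2$ and $\dim Y\leq2m-2$. If $\Theta_F$ is stably null
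on $T^{m+1}(F)$, then $\wid(F)\leq m$.
\end{lem}

\begin{proof}
Let $\sigma$ be a face of $[-1,1]^N$, and put
$\sigma^{(m)}=\sigma\cap\Sk_m$. Let $\partial_\sigma$ be the set of
$z\in Z^{m+1}$ such that $|z_c|=2$ for some $c$, or $\epsilon z_c\leq0$
for some coordinate $c$ that has the constant value $\epsilon=\pm1$ on
$\sigma$. The formula $(w,z)\mapsto[w-z]$ defines a pairing
\begin{equation}\label{duality}
 (\sigma/\sigma^{(m)})\wedge(Z^{m+1}/\partial_\sigma)\longrightarrow S^N.
\end{equation}

We claim that this is a Spanier--Whitehead duality. Filter the first
factor by skeleta and the second by the sets $Z^j$. The pairing of
$\Sk_j$ with $Z^{j+1}$ is trivial. For $j>m$, a $j$-face of $\sigma$ is
specified by a set $J$ of $j$ free coordinates and by signs $\epsilon_c$
for $c\notin J$. The same data index the cells of $Z^j\setminus Z^{j+1}$
outside $\partial_\sigma$, namely
\[
 \{z: z_c=0\ (c\in J),\quad 0<\epsilon_cz_c<2\ (c\notin J)\}.
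\]
A face and a cell with different data pair trivially. For equal data,
$(w,z)\mapsto w-z$ is a homeomorphism from the product of the open face
and the cell onto $(-1,1)^N$. Thus the pairing is a duality on each
filtration quotient, and the claim follows from the five lemma.

Write $Q=\Omega^\infty\Sigma^\infty$. Let $E_\sigma$ be the space of maps
$Z^{m+1}\to QS^N$ that send $\partial_\sigma$ to the base point, and let
$e\colon\sigma\to E_\sigma$ be adjoint to \eqref{duality}. By the claim,
$E_\sigma\simeq Q(\sigma/\sigma^{(m)})$. Let $H_\sigma$ be the homotopy
fiber of $e$. It consists of the pairs $(w,\gamma)$, where $w\in\sigma$
and $\gamma$ is a path in $E_\sigma$ from $e(w)$ to the base point.
Constant paths give an inclusion $\sigma^{(m)}\subseteq H_\sigma$. Since
$\sigma$ is contractible and $\sigma^{(m)}$ is $(m-1)$-connected, this
inclusion is equivalent to the stabilization map
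$\sigma^{(m)}\to Q\sigma^{(m)}$. By Freudenthal's theorem, the pair
$(H_\sigma,\sigma^{(m)})$ is $(2m-1)$-connected. Moreover,
$H_\sigma\subseteq H_{\sigma'}$ when $\sigma\subseteq\sigma'$.

The hypothesis gives a null-homotopy of $T^{m+1}(F)\to QS^N$. Its adjoint
is a map $y\mapsto(F(y),\gamma_y)$ that sends $F^{-1}(\sigma)$ into
$H_\sigma$ for every face $\sigma$. Triangulate $Y$ so that all the sets
$F^{-1}(\sigma)$ are subcomplexes. For a simplex $\Delta$, let
$\sigma(\Delta)$ be the smallest face containing $F(\Delta)$. Proceeding
by induction on dimension, deform the map on $\Delta$, relative to its
boundary and within $H_{\sigma(\Delta)}$, into $\sigma(\Delta)^{(m)}$.
Extend each deformation over the larger simplices $\Delta'$ within
$H_{\sigma(\Delta')}$. The result is a map $G\colon Y\to\Sk_m$ with
$G(\Delta)\subseteq\sigma(\Delta)$ for all $\Delta$. It is adapted to $F$.
\end{proof}

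The restriction on dimension disappears on passing to powers. We use a
cube of large dimension to reach the stable range, and then absorb one
copy of $Y$ at a time.

\begin{lem}\label{desuspension}
If $\Theta_F$ is stably null on $T^{m+1}(F)$, then
$\wid_\infty(F)\leq m$.
\end{lem}

\begin{proof}
Put $m_i=\dim Y+2+im$. Let $K_i$ be the $m_i$-skeleton of
$[-1,1]^{iN+m_0}$, and let $\iota_i$ be its inclusion in that cube.
Stably, $\Theta_F$ factors through $T^0(F)/T^{m+1}(F)$, and
$\Theta_{\iota_i}$ factors through $T^0(\iota_i)/T^{m_i+1}(\iota_i)$. By
\eqref{products},
\[
 T^{m_{i+1}+1}(F\times\iota_i)\subseteq
 \bigl(T^{m+1}(F)\wedge T^0(\iota_i)\bigr)\cup
 \bigl(T^0(F)\wedge T^{m_i+1}(\iota_i)\bigr).
\]
Hence $\Theta_{F\times\iota_i}$ is stably null on the left side. Since
$\dim(Y\times K_i)\leq2m_i-2$, Lemma~\ref{stable-range} gives a map
$Y\times K_i\to K_{i+1}$ adapted to $F\times\iota_i$.

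Composing these maps gives a map $Y^u\times K_0\to K_u$ adapted to
$F^{\times u}\times\iota_0$. Fix a point of $K_0$ and discard the last
$m_0$ coordinates. This shows that $\wid(F^{\times u})\leq m_0+um$.
\end{proof}

\section{Cartesian powers}

\begin{thm}\label{compression}
If $\Theta_F$ is $\MU$-null on $T^{k+1}(F)$, then $\wid_\infty(F)\leq k$.
\end{thm}

\begin{proof}
Fix $\delta\in(0,1)$ and $u\in\mathbb N$, and put
$j=\lceil\delta u\rceil$. For $E\subseteq\{1,\ldots,u\}$, let $P_E$ be
the $u$-fold smash product with $T^{k+1}(F)$ in the positions belonging
to $E$ and $T^0(F)$ in the others. Define $Q_E$ in the same way, with
$S^N$ in place of $T^0(F)$. For $E\supseteq E'$ there is an inclusion
$P_E\subseteq P_{E'}$, and $\Theta_F$ induces a map $Q_E\to Q_{E'}$. It
also induces a map of diagrams $P_E\to Q_E$. Let $U_i$ be the suspension
spectrum of the homotopy colimit of the $Q_E$ with $|E|\geq i$. These are
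finite spectra, and there are natural maps
\begin{equation}\label{tower}
 U_j\longrightarrow U_{j-1}\longrightarrow\cdots\longrightarrow
 U_0=S^{Nu}.
\end{equation}

Since $P_E\cap P_{E'}=P_{E\cup E'}$, the subcomplex
$P=\bigcup_{|E|\geq j}P_E$ is the homotopy colimit of the $P_E$ with
$|E|\geq j$. Thus the restriction of $\Theta_{F^{\times u}}$ to $P$
factors stably through \eqref{tower}. If a point of $([-2,2]^N)^u$ has
more than $ku+jN$ zero coordinates, then at least $j$ of its $u$ blocks
have more than $k$. Therefore
\begin{equation}\label{inclusion}
 T^{ku+jN+1}(F^{\times u})\subseteq P.
\end{equation}

We next show that each map in \eqref{tower} is $\MU$-null. By hypothesis,
the arrow $\MU\wedge T^{k+1}(F)\to\MU\wedge S^N$ of $\MU$-modules is the
direct sum of an arrow with zero target and an arrow with zero source.
The diagram $E\mapsto\MU\wedge Q_E$ is the external product, over $\MU$,
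of $u$ copies of this arrow. It is consequently a direct sum of diagrams,
each of which has a value $M$ at one set $E_0$ and is zero elsewhere. The
homotopy colimit of such a summand over $|E|\geq i$ is zero if $|E_0|<i$.
Otherwise it is the smash product of $M$ with the unreduced suspension of
the nerve of
\[
 \{E\subsetneq E_0:|E|\geq i\}.
\]
Taking complements in $E_0$ identifies this nerve with the
$(|E_0|-i-1)$-skeleton of the simplex on $E_0$. The inclusion of one
skeleton of a simplex in the next is null after suspension. So
$\MU\wedge U_{i+1}\to\MU\wedge U_i$ is null on every summand.

The complex $P$ has dimension at most $Nu+u\dim Y$, and \eqref{tower}
consists of at least $\delta u$ maps. Apply Corollary~\ref{ghosts} with
the slope $\delta/(1+\dim Y)$. For all large $u$, it shows that
$\Theta_{F^{\times u}}$ is stably null on $P$. By \eqref{inclusion} and
Lemma~\ref{desuspension},
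\[
 \wid_\infty(F)=\frac{\wid_\infty(F^{\times u})}u
 \leq k+\frac{\lceil\delta u\rceil N}u.
\]
Let $u\to\infty$ and then $\delta\to0$.
\end{proof}

\section{A vanishing criterion}

The following is an argument of Borsuk--Ulam type. We regard $S^{2R+1}$
as the unit sphere of $\C^{R+1}$, and write $[\zeta]\in\CP^R$ for the
line through $\zeta$.

\begin{prop}\label{criterion}
Let $F\colon Y\to[-1,1]^N$ be as above. Let
$h\colon Z^{k+1}\times\CP^R\to\R^N$ be continuous and satisfy, for each
coordinate $c$ and each sign $\epsilon=\pm1$,
\begin{equation}\label{signs}
 \epsilon h_c(z,\ell)<1\ \text{ if }\epsilon z_c\leq0,\qquad
 \epsilon h_c(z,\ell)>1\ \text{ if }\epsilon z_c=2.
\end{equation}
Suppose that there is a continuous map
$s\colon Y\times Z^{k+1}\times S^{2R+1}\to\C^R$ such that
$s(y,z,\lambda\zeta)=\lambda s(y,z,\zeta)$ for $|\lambda|=1$, and
\[
 F(y)=h(z,[\zeta])\quad\Longrightarrow\quad s(y,z,\zeta)\neq0.
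\]
Then $\wid_\infty(F)\leq k$.
\end{prop}

\begin{proof}
Put $P=Y\times Z^{k+1}\times\CP^R$, and let $\partial P$ be its part over
$\partial_F$. At each point of $\partial P$, \eqref{signs} gives a
coordinate in which $F(y)-z$ and $F(y)-h(z,\ell)$ are nonzero and have
the same sign. The two maps $(P,\partial P)\to(\R^N,\R^N\setminus0)$ are
therefore homotopic.

Let $\theta\in\widetilde{\MU}^N(T^{k+1}(F))$ be the class of $\Theta_F$,
and let $O_1\subseteq P$ be the open set on which $F(y)\neq h(z,\ell)$.
By the preceding paragraph, $\theta\times1\in\MU^N(P,\partial P)$ lifts
to $\MU^N(P,O_1)$.

The map $s$ is a section of the sum of $R$ copies of the dual of the
tautological line bundle. Let $O_2$ be the open set where it is nonzero.
If $x\in\MU^2(\CP^R)$ is the Euler class of that dual line bundle, then
$1\times x^R$ lifts to $\MU^{2R}(P,O_2)$. By hypothesis,
$O_1\cup O_2=P$, so $\theta\times x^R=0$. The projective bundle theorem
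gives
\[
 \MU^*(P,\partial P)=\widetilde{\MU}^*(T^{k+1}(F))[x]/(x^{R+1}),
\]
and hence $\theta=0$. Theorem~\ref{compression} applies.
\end{proof}

\chapter{Positive elements of small rank}\label{ch-small-rank}

We first construct a positive matrix function of small rank on a cube. We
then evaluate it along orbits and show that any sufficiently economical
way of detecting its range bounds the mean dimension.

\section{Generic maps on projective space}

Let $e_0,\ldots,e_q$ be the standard basis of $\C^{q+1}$. For $j\leq q$,
let $\CP^j\subseteq\CP^q$ consist of the lines in the span of
$e_0,\ldots,e_j$.

\begin{lem}\label{code}
Let $J$ be a finite set and let $q,\kappa\in\mathbb N$. For $c\in J$, let
$I_c\subseteq(-1,1)$ be a nondegenerate closed interval, and let
$\chi_c\colon[-1,1]\to[0,1]$ be continuous and equal to one near $I_c$.
Then there are continuous maps $\varphi_c\colon\CP^q\to I_c$ and
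$a_0\colon[-1,1]^J\to(\mathrm M_{q+1})_+$ such that, for every
$w\in[-1,1]^J$,
\begin{enumerate}
\item $\rank a_0(w)\leq\frac2\kappa\sum_{c\in J}\chi_c(w_c)$;
\item if $v\neq0$, $[v]\in\CP^j$, and $\varphi_c([v])=w_c$ for at least
$2j+\kappa$ indices $c$, then
$\langle a_0(w)v,v\rangle\geq\frac14\|v\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $p_\ell$ for the projection onto a line $\ell$, and give $\CP^q$
the metric $\|p_\ell-p_{\ell'}\|$. Choose a triangulation of mesh less
than $1/8$ in which every $\CP^j$ is a subcomplex. Choose values
$\varphi_c(\mathsf v)\in I_c$, for $c\in J$ and all vertices $\mathsf v$,
that are algebraically independent over $\mathbb Q$. Extend each
$\varphi_c$ affinely over the simplices.

Let $\Lambda(w)$ be the union, over $j$, of the sets of $\ell\in\CP^j$
such that $\varphi_c(\ell)=w_c$ for at least $2j+\kappa$ indices $c$. The
relation $\ell\in\Lambda(w)$ is closed. Put
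$n(w)=|\{c:w_c\in I_c\}|$.

Suppose that $\ell_1,\ldots,\ell_t\in\Lambda(w)$ have pairwise distances
at least $1/4$. We claim that
\begin{equation}\label{list}
 t\kappa\leq n(w).
\end{equation}
Let $\Delta_i$ be the simplex containing $\ell_i$ in its interior, and
put $J_i=\{c:\varphi_c(\ell_i)=w_c\}$. The simplices $\Delta_i$ are
pairwise disjoint, and $|J_i|\geq\dim\Delta_i+\kappa$. Choose a vertex
$\mathsf v_i$ of each $\Delta_i$. Let $\mathbb F$ be the field generated
by the values $\varphi_c(\mathsf v)$ at all the remaining vertices. For
$c\in J_i$, the equation $\varphi_c(\ell_i)=w_c$ can be solved for
$\varphi_c(\mathsf v_i)$. Thus $\sum_i|J_i|$ numbers that are
algebraically independent over $\mathbb F$ belong to the extension of
$\mathbb F$ generated by the barycentric coordinates of the $\ell_i$ and
by the $w_c$ with $c\in\bigcup_iJ_i$. This extension has transcendence
degree at most $\sum_i\dim\Delta_i+n(w)$, which proves \eqref{list}.

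Choose a maximal such family, and put $A_w=\sum_ip_{\ell_i}$. Then
$\Tr A_w\leq n(w)/\kappa$, and $\langle A_wv,v\rangle>15/16$ for every
unit vector $v$ with $[v]\in\Lambda(w)$. The relation is closed and
$\CP^q$ is compact. Hence, for all $w'$ in a neighborhood of $w$,
\[
 \Tr A_w\leq\frac1\kappa\sum_c\chi_c(w_c'),\qquad
 \langle A_wv,v\rangle\geq\frac34
 \quad(\|v\|=1,\ [v]\in\Lambda(w')).
\]
Both conditions are preserved by convex combinations. A partition of
unity therefore gives a continuous positive matrix function $A$ such that
$A(w')$ satisfies them for every $w'$. Put $a_0=(A-\frac12)_+$. Then
$\rank a_0\leq2\Tr A$ and $a_0\geq A-\frac12$, which give (1) and (2).
\end{proof}

\section{Embedding bounds and mean dimension}

The next definition isolates the one consequence of comparison that we
use.

\begin{defn}\label{embedding-bound}
A number $\beta>0$ is an \emph{embedding bound} for $(X,\Gamma)$ if there
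is $\eta>0$ with the following property. Let
$a\in\mathrm M_n(\mathrm C(X))_+$ satisfy $\int\rank a\,d\mu<\eta$ for
every $\mu$. Then, for every sufficiently invariant $W$, there are an
integer $R\leq\beta|W|$ and a continuous map
\[
 M\colon X\longrightarrow\Hom(\ell^2(W)\otimes\C^n,\C^R)
\]
such that $M(x)\xi\neq0$ whenever
\begin{equation}\label{detected}
 \xi\neq0,\qquad\langle\pi_x(a)\xi,\xi\rangle\geq\tfrac14\|\xi\|^2.
\end{equation}
\end{defn}

\begin{thm}\label{mdim-bound}
If $\beta$ is an embedding bound for $(X,\Gamma)$, then
$\mdim(X,\Gamma)\leq2\beta$.
\end{thm}

\begin{proof}
Let $\eta$ be as in Definition~\ref{embedding-bound}. Fix $\eps>0$ and an
open cover $\mathcal U=\{U_1,\ldots,U_D\}$ of $X$. Choose continuous
functions $f_i\colon X\to[-1,1]$ such that $f_i=-1$ outside $U_i$ and the
sets $\{f_i=1\}$ cover $X$. Write $[D]=\{1,\ldots,D\}$, and for a finite
$W\subseteq\Gamma$ put
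\[
 f^W(x)=(f_i(gx))_{(g,i)\in W\times[D]}\in[-1,1]^{W\times[D]}.
\]

\medskip
\noindent\emph{Step 1: the positive element.}
Choose an integer $\kappa>2D/\eta$ and a finite set $K\subseteq\Gamma$
with $|K|\geq\kappa/\eps$. Put $L=K^{-1}K$, $J=L\times[D]$, and $q=|J|$.
Choose $I_c$ and $\chi_c$ as in Lemma~\ref{code}, with the supports of
the $\chi_c$ pairwise disjoint. Let $\varphi_c$ and $a_0$ be given by
that lemma, and set $a=a_0\circ f^L$. By invariance of $\mu$ and
disjointness of the supports,
\[
 \int\rank a\,d\mu\leq\frac2\kappa\sum_{i=1}^D
 \int\sum_{g\in L}\chi_{(g,i)}(f_i(x))\,d\mu(x)\leq\frac{2D}\kappa<\eta.
\]

For the next two steps, let $W$ be so invariant that
Definition~\ref{embedding-bound} supplies $R$ and $M$ for this element
$a$, and that $|KW|\leq2|W|$ and $|W|\geq1/\eps$. Choose a maximal set
$C\subseteq W$ for which the sets $K\gamma$, $\gamma\in C$, are disjoint.
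Then $|C|\leq2|W|/|K|$, and there is a partition
$W=\bigsqcup_{\gamma\in C}W_\gamma$ with $W_\gamma\subseteq L\gamma$. Put
\begin{equation}\label{k}
 k=2R+\kappa|C|+1\leq(2\beta+3\eps)|W|.
\end{equation}
We will find a compact polyhedron $Y$, a piecewise linear map
$F\colon Y\to[-1,1]^{W\times[D]}$, and a continuous map
$y\colon X\to Y$ such that
\begin{equation}\label{model}
 F\circ y=f^W,\qquad\wid_\infty(F)\leq k.
\end{equation}
If $k\geq D|W|$, the cube itself will do. Assume that $k<D|W|$.

\medskip
\noindent\emph{Step 2: vectors attached to the zero coordinates.}
Let $Z=Z^{k+1}\subseteq[-2,2]^{W\times[D]}$. For $z\in Z$, $\gamma\in C$,
and $0\leq j\leq q$, put
\[
 n_\gamma(z)=\sum_{c\in W_\gamma\times[D]}(1-|z_c|)_+,\qquad
 \omega_{\gamma,j}(z)=(n_\gamma(z)-2j-\kappa)_+.
\]
We have $n_\gamma(z)\leq q$ and $\sum_\gamma n_\gamma(z)\geq k+1$. The
number of pairs $(\gamma,j)$ with $\omega_{\gamma,j}(z)>0$ is therefore
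at least
\[
 \sum_{\gamma\in C}\frac{n_\gamma(z)-\kappa}2
 \geq\frac{k+1-\kappa|C|}2=R+1.
\]
Choose linear functionals $l_{\gamma,j}$ on $\C^{R+1}$, any $R+1$ of
which are linearly independent. For $\zeta\in S^{2R+1}$ define
\[
 v_\gamma(z,\zeta)=\sum_{j=0}^q
 \omega_{\gamma,j}(z)\,l_{\gamma,j}(\zeta)\,e_j\in\C^{q+1}.
\]
These vectors are never all zero. By compactness, there is $\nu>0$ such
that $\max_\gamma\|v_\gamma\|>\nu$ on $Z\times S^{2R+1}$.

Let $\rho\colon[-2,2]\to[-2,2]$ be the odd function with
$\rho(t)=2(t-1)_+$ for $t\geq0$. Each coordinate $c\in W\times[D]$ is
uniquely of the form $(g\gamma,i)$ with $g\gamma\in W_\gamma$ and
$g\in L$. Define
\begin{align*}
 h_c(z,[\zeta])&=\rho(z_c)+
 \min\{1,\|v_\gamma\|/\nu\}\,\varphi_{(g,i)}([v_\gamma]),\\
 \xi(z,\zeta)&=\sum_{\gamma\in C}\delta_\gamma\otimes
 (\|v_\gamma\|-\nu)_+v_\gamma\in\ell^2(W)\otimes\C^{q+1},
\end{align*}
where the second term of $h_c$ is zero if $v_\gamma=0$. Both maps are
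continuous. Since $|\varphi_{(g,i)}|<1$, the map $h$ satisfies
\eqref{signs}. The vector $\xi(z,\zeta)$ is nonzero, and
$\xi(z,\lambda\zeta)=\lambda\xi(z,\zeta)$ for $|\lambda|=1$.

We claim that, for $x\in X$,
\begin{equation}\label{key}
 f^W(x)=h(z,[\zeta])\quad\Longrightarrow\quad M(x)\xi(z,\zeta)\neq0.
\end{equation}
Assume the equation, and consider $\gamma$ with $\|v_\gamma\|>\nu$. Let
$j$ be the index of the last nonzero entry of $v_\gamma$. Then
$[v_\gamma]\in\CP^j$ and $n_\gamma(z)>2j+\kappa$. Hence more than
$2j+\kappa$ coordinates $c=(g\gamma,i)\in W_\gamma\times[D]$ satisfy
$|z_c|<1$. For each of them $\rho(z_c)=0$, and the equation reads
\[
 f^L(\gamma x)_{(g,i)}=f_i(g\gamma x)=\varphi_{(g,i)}([v_\gamma]).
\]
Lemma~\ref{code}(2) gives
$\langle a(\gamma x)v_\gamma,v_\gamma\rangle\geq\frac14\|v_\gamma\|^2$.
Summing over $\gamma$ shows that $\xi(z,\zeta)$ satisfies
\eqref{detected}, and \eqref{key} follows.

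\medskip
\noindent\emph{Step 3: a polyhedral model.}
Consider the pairs
\[
 (w,M')\in[-1,1]^{W\times[D]}\times
 \Hom(\ell^2(W)\otimes\C^{q+1},\C^R)
\]
such that $M'\xi(z,\zeta)\neq0$ for all $(z,\zeta)$ with
$w=h(z,[\zeta])$. They form an open set, since $Z\times S^{2R+1}$ is
compact. By \eqref{key}, this open set contains the image of the map
$y(x)=(f^W(x),M(x))$. Choose a compact polyhedron $Y$ that contains the
image and lies in the open set, and put $F(w,M')=w$.
Proposition~\ref{criterion}, with $s((w,M'),z,\zeta)=M'\xi(z,\zeta)$,
proves \eqref{model}.

\medskip
\noindent\emph{Step 4: tiling the group.}
Partition $\Gamma$ into right translates of shapes $W_1,\ldots,W_S$ to
which Steps 1--3 apply. Let $y_s\colon X\to Y_s$ and $F_s$ be as in
\eqref{model} for $W_s$. By \eqref{k}, there is a constant $c_0$ such
that
\[
 \wid(F_s^{\times u})\leq(2\beta+4\eps)|W_s|u+c_0,
 \qquad u\geq1,\quad1\leq s\leq S.
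\]
Let $\Omega\subseteq\Gamma$ be finite, and let $\Omega'$ be the union of
the tiles that meet it. Suppose that $u_s$ of these tiles have shape
$W_s$. Map $X$ into $\prod_sY_s^{u_s}$, using $x\mapsto y_s(tx)$ for the
tile $W_st$. The composite with $\prod_sF_s^{\times u_s}$ is
$f^{\Omega'}$. Composing instead with suitable adapted maps, we obtain a
continuous map
\[
 G\colon X\longrightarrow\Sk_m\subseteq[-1,1]^{\Omega'\times[D]},\qquad
 m\leq(2\beta+4\eps)|\Omega'|+Sc_0,
\]
such that $G_{(g,i)}(x)=f_i(gx)$ whenever $|f_i(gx)|=1$.

For $\iota\colon\Omega'\to[D]$, let $O_\iota$ be the set of $w$ with
$w_{(g,\iota(g))}>-1$ for all $g\in\Omega'$. These open sets cover
$G(X)$, and $G^{-1}(O_\iota)\subseteq\bigcap_gg^{-1}U_{\iota(g)}$. Since
$\dim G(X)\leq m$, it follows that
\[
 \mathcal D(\mathcal U^\Omega)\leq\mathcal D(\mathcal U^{\Omega'})\leq m.
\]
Finally, $\Omega'\subseteq(\bigcup_sW_sW_s^{-1})\Omega$, so
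$|\Omega'|=|\Omega|+o(|\Omega|)$. Thus
$\lim_\Omega\mathcal D(\mathcal U^\Omega)/|\Omega|\leq2\beta+4\eps$. The
cover and $\eps$ were arbitrary.
\end{proof}

\chapter{Radius of comparison and Jiang--Su stability}\label{ch-comparison}

It remains to obtain embedding bounds from comparison. For this we need
target elements whose rank is nearly a prescribed constant, and whose
range can be mapped injectively into a fixed space of about that
dimension. We find them in $\mathrm C(X)$ for minimal actions and in
$\mathrm C^*(\Gamma)$ for free actions.

\section{Target elements}

\begin{lem}\label{targets}
Let $s\geq0$ and $\eps>0$.
\begin{enumerate}
\item There is $b\in\mathrm M_\infty(\mathrm C^*(\Gamma))_+$ with
$s<\mathrm d_{\tau_0}(b)<s+\eps$.
\item If $X$ is infinite and the action is minimal, there are a diagonal
matrix $b\in\mathrm M_\infty(\mathrm C(X))_+$ and
$\psi\in\mathrm C(X)_+$ such that $\rank b\leq\psi$ and, for every $\mu$,
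\[
 \int\rank b\,d\mu>s,\qquad\int\psi\,d\mu=s+\eps.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (1), choose a finite $K\subseteq\Gamma$ with $|K|>2/\eps$, and put
$t=|K|^{-1}\sum_{g\in K}u_g$. Then $\tau_0(t^*t)=1/|K|$. The trivial
representation gives $\|t^*t\|=1$, and $\tau_0$ is faithful by
amenability. Hence $b_0=(t^*t-\frac12)_+$ satisfies
$0<\mathrm d_{\tau_0}(b_0)\leq2/|K|<\eps$. A suitable direct sum of
copies of $b_0$ has the required rank.

For (2), all orbits are infinite. There is therefore a nonempty open set
$U$ with more than $1/\eps$ disjoint translates, so that $\mu(U)<\eps$
for every $\mu$. Choose a nonzero $\phi\in\mathrm C(X)_+$ supported in
$U$. By minimality, $\bar\phi=\sum_{g\in K}\phi\circ g$ is strictly
positive for some finite $K$. Put
\[
 \psi(x)=(s+\eps)\,\phi(x)\sum_{g\in K}\frac1{\bar\phi(g^{-1}x)}.
\]
Invariance gives $\int\psi\,d\mu=s+\eps$. For an integer
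$n\geq\|\psi\|$, the matrix
$b=\operatorname{diag}((\psi-1)_+,\ldots,(\psi-n)_+)$ satisfies
$\psi-1_U\leq\rank b\leq\psi$.
\end{proof}

\section{The radius of comparison}

\begin{thm}\label{main}
Suppose that $X$ is infinite and that the action is minimal or free. Then
\[
 \rc(\mathrm C(X)\rtimes\Gamma)\geq\tfrac12\mdim(X,\Gamma).
\]
\end{thm}

\begin{proof}
Let $r$ be a comparison bound for $B$, and let $\eps>0$. By
Theorem~\ref{mdim-bound}, it suffices to show that $r+3\eps$ is an
embedding bound. We take $\eta=\eps$.

Apply Lemma~\ref{targets} with $s=r+\eps$, using part (2) if the action
is minimal and part (1) otherwise. In the latter case the action is free.
A partition of unity then shows that every trace on $B$ vanishes on
$\mathrm C(X)u_g$ for $g\neq e$, and hence restricts to $\tau_0$ on
$\mathrm C^*(\Gamma)$. In both cases we obtain
$b\in\mathrm M_{n'}(B)_+$ with $\mathrm d_\tau(b)>r+\eps$ for every
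$\tau\in\mathrm T(B)$.

Let $a\in\mathrm M_n(\mathrm C(X))_+$ satisfy $\int\rank a\,d\mu<\eps$
for every $\mu$. Then $a\precsim b$. Choose an $n'\times n$ matrix $v$ of
finite Fourier sums with $\|v^*bv-a\|<1/8$, and let $K\ni e$ be a finite
set containing their supports. If $\xi\in\ell^2(W)\otimes\C^n$ satisfies
\eqref{detected}, then $\xi'=\pi_x(v)\xi$ belongs to
$\ell^2(KW)\otimes\C^{n'}$, and
\begin{equation}\label{witness}
 \langle\pi_x(b)\xi',\xi'\rangle>\tfrac18\|\xi\|^2.
\end{equation}

Suppose first that the action is minimal, and put
$R=\lfloor(r+3\eps)|W|\rfloor$. The vector $\pi_x(b^{1/2})\xi'$ is
nonzero by \eqref{witness}. Since $b$ is diagonal, the number of its
nonzero coordinates is at most $\sum_{g\in KW}\psi(gx)$. By
\eqref{averages}, this is at most $R$ for all $x$ when $W$ is
sufficiently invariant. As in \cite[Lemma~2.1]{EN}, choose a linear map
$V\colon\ell^2(KW)\otimes\C^{n'}\to\C^R$ that annihilates no nonzero
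vector with at most $R$ nonzero coordinates; a Vandermonde matrix will
do. Then $M(x)\xi=V\pi_x(b^{1/2}v)\xi$ has the required property.

In the other case, put $\gamma=1/(8(1+\|v\|^2))$. Let $V$ be the spectral
projection of the constant matrix $\Pi_{KW}(b)$ for the interval
$(\gamma,\infty)$. By \eqref{szego}, its rank $R$ is at most
$(r+3\eps)|W|$ when $W$ is sufficiently invariant. If $V\xi'=0$, then
$\langle\pi_x(b)\xi',\xi'\rangle\leq\gamma\|v\|^2\|\xi\|^2$, contrary to
\eqref{witness}. Identify the range of $V$ with $\C^R$ and take
$M(x)\xi=V\pi_x(v)\xi$.
\end{proof}

\begin{cor}\label{Z-stable}
If $\mathrm C(X)\rtimes\Gamma$ is simple and $\mathcal Z$-stable, then
$\mdim(X,\Gamma)=0$.
\end{cor}

\begin{proof}
We may assume that $X$ is infinite. Simplicity implies that the action is
minimal. The algebra $B$ is unital and nuclear and has a tracial state,
so it has strict comparison by \cite[Corollary~4.6]{Rordam}. Thus
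$\rc(B)=0$, and Theorem~\ref{main} applies.
\end{proof}

\begin{rem}
For a minimal action on an infinite space, the proof locates the failure
of comparison. Suppose that $0\leq s<\frac12\mdim(X,\Gamma)$. Then there
is one diagonal matrix $b$ over $\mathrm C(X)$ with $\mathrm d_\tau(b)>s$
for all $\tau$, and there are positive matrices $a$ over $\mathrm C(X)$
with $\sup_\tau\mathrm d_\tau(a)$ arbitrarily small, such that
$a\not\precsim b$ in $B$.
\end{rem}

\section{The orbit radius of comparison}

We recall the part of the definition in \cite[Section~4.3]{ELNW} that we
need, specialized to $A=\mathrm C(X)$ and to the trivial collar. Suppose
that $t>\orc(\mathrm C(X),\alpha)$. Let $a,y$ be positive matrices of
finite Fourier sums, and let $\delta_1,\delta_2>0$. Then, for all
sufficiently invariant $W$, the inequalities
\begin{equation}\label{orbit-gap}
 \rank(\Pi_W(a)(x)-\delta_1)_++t|W|<\rank(\Pi_W(y)(x)-\delta_2)_+,
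 \qquad x\in X,
\end{equation}
imply that
\begin{equation}\label{orbit-comparison}
 (\Pi_W(a)-2\delta_1)_+\precsim(\Pi_W(y)-\delta_2/2)_+
 \quad\text{in }\mathrm M_\infty(\mathrm C(X)).
\end{equation}

\begin{thm}\label{orbit}
For every action $\alpha$ of $\Gamma$ on $X$,
\[
 \orc(\mathrm C(X),\alpha)=\tfrac12\mdim(X,\Gamma).
\]
\end{thm}

\begin{proof}
The inequality $\leq$ is proved in \cite[Section~4.3]{ELNW}. For the
converse, let $t>\orc(\mathrm C(X),\alpha)$ and $\eps>0$. We show that
$t+3\eps$ is an embedding bound, with $\eta=\eps$.

By Lemma~\ref{targets}(1), choose $b$ with
$t+2\eps<\mathrm d_{\tau_0}(b)<t+3\eps$. Choose $\delta>0$ and a
continuous function $h\colon[0,\infty)\to[0,1]$ that vanishes on
$[0,2\delta]$ and satisfies $\tau_0(h(b))>t+2\eps$. Let $y$ be a positive
matrix over $\C[\Gamma]$ with $\|y-b\|<\delta/4$. Corresponding
eigenvalues of $\Pi_W(y)$ and $\Pi_W(b)$ differ by less than $\delta/4$.
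Put $y_0=(\Pi_W(y)-\delta/2)_+$ and $R=\rank y_0$. For sufficiently
invariant $W$, \eqref{szego} gives
\[
 \rank(\Pi_W(y)-\delta)_+\geq(t+2\eps)|W|,\qquad R\leq(t+3\eps)|W|.
\]

Let $a\in\mathrm M_n(\mathrm C(X))_+$ satisfy $\int\rank a\,d\mu<\eps$
for every $\mu$. The function $\Tr\min\{16a,1\}$ is continuous and lies
between $\rank(a-\frac1{16})_+$ and $\rank a$. By \eqref{averages}, the
rank of $(\Pi_W(a)(x)-\frac1{16})_+$ is less than $2\eps|W|$ for all $x$
when $W$ is sufficiently invariant. Thus \eqref{orbit-gap} holds with
$\delta_1=1/16$ and $\delta_2=\delta$. By \eqref{orbit-comparison}, there
is a matrix $v$ over $\mathrm C(X)$ with
\[
 \|v^*y_0v-(\Pi_W(a)-\tfrac18)_+\|<\tfrac18.
\]
If $\xi$ satisfies \eqref{detected}, then
$\langle(\Pi_W(a)(x)-\frac18)_+\xi,\xi\rangle\geq\frac18\|\xi\|^2$, and
hence $y_0^{1/2}v(x)\xi\neq0$. The maps $M(x)=y_0^{1/2}v(x)$ take values
in the range of the constant matrix $y_0$, which has dimension $R$.
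Theorem~\ref{mdim-bound} now gives $\mdim(X,\Gamma)\leq2(t+3\eps)$.
\end{proof}

\end{document}
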